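\documentclass[10pt,leqno]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\title{\sc The complete list of simple infinite-dimensional linearly compact Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\F{\mathbb{F}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\s{\mathfrak{s}}
\def\ev{{\bar 0}}
\def\od{{\bar 1}}
\def\d{\partial}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
We determine all simple infinite-dimensional linearly compact Lie superalgebras over an algebraically closed field of characteristic zero. They form eleven series and five exceptional superalgebras, which is one series more than in the list published by Kac in 1998. From the earlier proof we use only the classification of consistent gradings; the rest is replaced by a short argument based on Cartan's theorem. We also complete the classification of forms of these superalgebras over any field of characteristic zero.

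\medskip\noindent
{\it Keywords:} Linearly compact Lie superalgebra, Weisfeiler filtration, filtered deformation, $\F$-form.
\end{abstract}

\section*{Introduction}

By Cartan's theorem \cite{C}, \cite{G}, a simple infinite-dimensional linearly compact Lie algebra is one of $W_m$, $S_m$, $H_m$, $K_m$. The corresponding problem for Lie superalgebras was treated by Kac \cite{K}. His list consists of the ten series
$$\begin{array}{c}
W(m,n),\quad S(m,n),\quad H(m,n),\quad K(m,n),\quad HO(n,n),\quad SHO(n,n),\\[2pt]
KO(n,n+1),\quad SKO(n,n+1;\beta),\quad SHO^\sim(n,n),\quad SKO^\sim(n,n+1),
\end{array}$$
and of $E(1,6)$, $E(3,6)$, $E(3,8)$, $E(4,4)$, $E(5,10)$. It is the basis of the work of Cantarini and Kac on maximal subalgebras \cite{CantaK} and on automorphisms and forms \cite{Aut}.

The proof in \cite{K} has three stages. One constructs a Weisfeiler filtration for which the $\g_0$-module $\g_{-1}$ is strongly transitive. One then finds the possible associated graded superalgebras (see also \cite{CK}, \cite{CCK}, \cite{S}). Finally one computes their filtered deformations \cite{CKdef}. A conceptual replacement for the last stage was asked for in \cite{ICM}.

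This list is not complete, and our main result is the complete one (Theorem \ref{main}): {\em a simple infinite-dimensional linearly compact Lie superalgebra either belongs to the list above, or is isomorphic to the derived algebra $SKO^\approx(n,n+1)$ of}
$$\{X\in KO(n,n+1)\mid X\big((1+\xi_1\cdots\xi_n)\,v_1\big)=0\},\qquad n\geq 2\ \mbox{even}.$$
Here $v_\beta$ is the density whose stabilizer defines $SKO(n,n+1;\beta)$. The superalgebra $SKO^\approx(n,n+1)$ is a filtered deformation missing from \cite{CKdef}. For this reason completeness cannot be obtained by quoting the earlier proof, and we give a different one.

We first show that the even part of a simple superalgebra $L$ has a unique maximal open subalgebra, and maps onto one of Cartan's four algebras (Theorem \ref{even}). This forces $\g_0$ to contain many operators of rank one. When $\g_{-1}$ is not purely odd, these operators determine $\g_{-1}$ by linear algebra, without the classification of strongly transitive modules or of simple finite-dimensional Lie superalgebras (Section \ref{module}). Three of the seven resulting cases disappear after a change of the maximal subalgebra (Section \ref{change}). In the other four we recover $L$ from a Darboux theorem or a known prolongation, and the deformation problem reduces to listing the $sl_n$-invariant functions (Section \ref{reconstruction}). The case of a purely odd $\g_{-1}$ is treated in Section \ref{consistent}. There we rely on Kac's classification of consistent gradings, stated as Theorem \ref{kac}; it is the only step of the classification in \cite{K} that we use. In Section \ref{forms} we extend the results of \cite{Aut} to the eleventh series.

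The characteristic variety and the use of normalizers go back to Guillemin \cite{G}, and were brought to the super case in \cite{K}. The use of rank one operators for Lie algebras is classical \cite{GQS}. The definition of $SKO^\approx$ follows the pattern of $SHO^\sim$ and $SKO^\sim$. Exceptional deformations in the family $SKO$ at special values of the parameter were studied by Kochetkov \cite{Ko} and by Leites and Shchepochkina \cite{LS}.

The base field $\K$ is algebraically closed of characteristic zero. Subspaces and ideals are $\Z/2\Z$-graded, and $L$ always denotes a simple infinite-dimensional linearly compact Lie superalgebra. For notation not explained here see \cite{Aut}.

\section{Filtrations and the Series $\boldsymbol{SKO^\approx(n,n+1)}$}\label{series}

Let $L_0$ be a maximal open subalgebra of $L$, and let $L_{-1}$ be minimal among the $L_0$-stable subspaces properly containing $L_0$. The Weisfeiler filtration of $L$ is defined, for $j\geq 1$, by $L_{-j-1}=L_{-j}+[L_{-1},L_{-j}]$ and $L_j=\{a\in L_{j-1}\mid [a,L_{-1}]\subset L_{j-1}\}$. The associated graded superalgebra $G=\oplus_{j\geq -d}\,\g_j$ has the following properties:
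\begin{itemize}
\item[(G)] $\dim\g_j<\infty$; the negative part is generated by $\g_{-1}$; no non-zero element of $\g_j$, $j\geq 0$, commutes with $\g_{-1}$; the $\g_0$-module $\g_{-1}$ is irreducible.
\end{itemize}
We write $V=\g_{-1}$ and $\g=\g_0\subset gl(V)$.

The following facts are standard. The superalgebra $L$ acts faithfully and transitively on a formal supermanifold $M$, with isotropy $L_0$. The $L$-invariant sections and subbundles of a homogeneous bundle on $M$ correspond to the $L_0$-invariant vectors and subspaces of its fibre at the origin. Even and odd symplectic forms and contact distributions are standard in suitable coordinates. The same holds for volume forms if $M$ has an even coordinate.

\begin{lemma}\label{easy}
$(a)$ If $\g$ contains the identity of $V$, then $L$ is isomorphic to the completion of $G$.

\noindent
$(b)$ Let $L$ be an open subalgebra of a linearly compact Lie superalgebra $\tilde L$. Then $L$ is an ideal of $\tilde L$. If $\tilde L$ has a simple open ideal $S$, then $L=S$.
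\end{lemma}
\pf
$(a)$ A lift of the identity acts on $\g_j$ by $-j$, so its eigenspaces split the filtration. $(b)$ Since $L$ has no non-trivial finite-dimensional modules, it acts trivially on $\tilde L/L$. Finally, $L\cap S$ is a non-zero ideal of both $L$ and $S$.
\qed

Let $\mathcal{O}=\K[[x_1,\dots,x_n]]\otimes\Lambda(\xi_1,\dots,\xi_n,\tau)$, $n\geq 2$, and put
$$E=\sum_i(x_i\d_{x_i}+\xi_i\d_{\xi_i}),\quad \Delta=\sum_i\d_{x_i}\d_{\xi_i},\quad \Phi=\sum_i x_i\xi_i,\quad \Pi=\xi_1\cdots\xi_n .$$
The superalgebra $KO(n,n+1)$ is $\mathcal{O}$ with reversed parity. If $p(f)$ is the parity of $f$ as a function, then $f$ corresponds to the vector field
$$X_f=(2-E)(f)\,\d_\tau-(-1)^{p(f)}\d_\tau(f)E-\sum_i\big(\d_{x_i}(f)\,\d_{\xi_i}+(-1)^{p(f)}\d_{\xi_i}(f)\,\d_{x_i}\big),$$
and $[f,g]=X_f(g)+2(-1)^{p(f)}\d_\tau(f)g$. In the principal grading $x_i,\xi_i$ have degree $1$, $\tau$ has degree $2$, and $\deg X_f=\deg f-2$.

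The functions independent of $\tau$, taken modulo constants, form $HO(n,n)$. The quadratic ones form $\tilde P(n)=P(n)+\K\Phi$, where $P(n)$ is the kernel of $\Delta$. We put $c\tilde P(n)=\tilde P(n)+\K\tau$.

For $\beta\in\K$ let
$$\delta_\beta(f)=-2(-1)^{p(f)}\big(\Delta f+(E-n\beta)\d_\tau f\big).$$
This is a linear combination of the cocycles ${\rm div}\,X_f$ and $(-1)^{p(f)}\d_\tau f$. Hence $f\cdot(g\,v_\beta)=(X_fg+\delta_\beta(f)g)\,v_\beta$ defines an action of $KO(n,n+1)$ on $\mathcal{O}v_\beta$. If $\varphi$ is an even function vanishing at the origin, the stabilizer of $e^\varphi v_\beta$ is
$$S_\beta(\varphi)=\{f\in\mathcal{O}\mid \delta_\beta(f)+X_f(\varphi)=0\}.$$
The derived algebra of $S_\beta(0)$ is the simple superalgebra $SKO(n,n+1;\beta)$, and it has codimension at most one. For odd $n$ one has $SKO^\sim(n,n+1)=S_{(n+2)/n}(\tau\Pi)$. For even $n$ we define $SKO^\approx(n,n+1)$ as the closed derived algebra of $S_1(\Pi)$.

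\begin{proposition}\label{new}
Let $n\geq 2$ be even. Then $S_1(\Pi)=(1-\frac12\Pi)\,S_1(0)$, and $SKO^\approx(n,n+1)$ is a simple ideal of codimension at most one in $S_1(\Pi)$.
\end{proposition}
\pf
We have $X_f(\Pi)=-(-1)^{p(f)}n\,\d_\tau(f)\Pi-\sum_i\d_{x_i}(f)\,\d_{\xi_i}(\Pi)$. It follows that
$$\delta_1(\Pi f)=\Pi\,\delta_1(f)+2X_f(\Pi),\qquad X_{\Pi f}(\Pi)=0 .$$
So $g=(1-\frac12\Pi)f$ satisfies $\delta_1(g)+X_g(\Pi)=(1-\frac12\Pi)\delta_1(f)$, which proves the first claim.

Thus $S_1(\Pi)$ has the same associated graded superalgebra as $S_1(0)$. A non-zero graded ideal of $S_1(0)$ or of $SKO(n,n+1;1)$ contains $\g_{-1}$, and hence contains $SKO(n,n+1;1)$. Therefore a non-zero closed ideal of $S_1(\Pi)$, or of its derived algebra, has codimension at most one in $S_1(\Pi)$. The second claim follows.
\qed

\section{On the Even Part}\label{evenpart}

For a subalgebra $H$ of finite codimension in a Lie superalgebra $A$, put $H_j=A$ for $j<0$, $H_0=H$, and $H_{j+1}=\{a\in H_j\mid[a,A]\subset H_j\}$. Then $H_j/H_{j+1}$ embeds in ${\rm Hom}(S^{j+1}(A/H),A/H)$.

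Let $H$ be a proper open subalgebra of $L$. Then the $H_j$ form a base of neighbourhoods of zero. The graded dual $M_H$ of $\oplus_j H_j/H_{j+1}$ is a finitely generated module over the polynomial ring $S((L/H)_\ev)$. In particular, $H$ does not contain $L_\ev$. Note also that the normalizer of a proper open subspace of $L$ is a proper open subalgebra.

\begin{theorem}\label{even}
The Lie algebra $L_\ev$ has a proper open subalgebra $\h$ which contains all its proper open subalgebras. The quotient $R$ of $L_\ev$ by the largest ideal contained in $\h$ is one of $W_m$, $S_m$, $H_m$, $K_m$, and $\h$ is the preimage of the isotropy subalgebra of $R$.
\end{theorem}
\pf
Fix a proper open subalgebra $H$ of $L$. Let $\Lambda$ be the set of $a\in L_\ev$ such that, for some $k\geq 1$,
$$({\rm ad}\,a)^kH_j\subset H_{j-k+1}\quad\mbox{for all }j.$$
This means that the class of $a$ in $(L/H)_\ev$ lies in the radical of the annihilator of $M_H$. So $\Lambda$ is a subspace containing $H_\ev$, and $\Lambda\neq L_\ev$ because $\dim M_H=\infty$. In characteristic zero, a derivation preserving an ideal of a polynomial ring preserves its radical. Hence $[H_\ev,\Lambda]\subset\Lambda$.

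The space $\Lambda$ does not depend on $H$. Indeed, for another choice $H'$ there is $c$ such that $H'_{j+c}\subset H_j$ and $H_{j+c}\subset H'_j$ for all $j$. For $a\in\Lambda$ we get $({\rm ad}\,a)^{kl}H'_j\subset H'_{j-kl+l-2c}$, and it suffices to take $l=2c+1$.

Let $\h$ be the normalizer of $\Lambda$ in $L_\ev$. By the above, $\h$ contains the even part of every proper open subalgebra of $L$. It is itself the even part of such a subalgebra, namely of the normalizer of $\Lambda\oplus L_\od$. So $\h\subset\Lambda\neq L_\ev$. A proper open subalgebra $\mathfrak{a}$ of $L_\ev$ normalizes $\mathfrak{a}\oplus L_\od$, hence lies in $\h$.

Suppose that $\dim R<\infty$. A line of $R$ outside the image of $\h$ is a subalgebra, so $\dim R=1$. Then $\Lambda=\h$ is an ideal of $L_\ev$, contrary to $\h\neq L_\ev$. Thus $R$ is an infinite-dimensional primitive Lie algebra. By Cartan's theorem \cite{C}, \cite{G}, it is one of $W_m$, $S_m$, $CS_m$, $H_m$, $CH_m$, $K_m$. The algebras $CS_m$ and $CH_m$ have a transitive ideal of codimension one, and are therefore excluded.
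\qed

Put $T=L_\ev/\h$, so that $\dim T=m$. We speak of the {\em contact case} if $R=K_m$ with $m\geq3$. In that case the only non-trivial $\h$-submodule of $T$ is a hyperplane $D$. In all other cases $T$ is irreducible.

For $m\geq2$, fix a Levi subalgebra of $\h$, and let $\s$ be its simple ideal acting non-trivially on $T$. Thus $\s$ is $sl_m$, $sp_m$ or, in the contact case, $sp_{m-1}$. As an $\s$-module, $L$ is a product of finite-dimensional modules.

The bracket induces a symmetric $\h$-invariant pairing $L_\od\times L_\od\to T$. Let $Q$ be the quotient of $L_\od$ by its kernel. We obtain a finite-dimensional $\h$-module with a non-degenerate invariant pairing
$$\mu:S^2Q\to T .$$
If $P\subset Q$ is an isotropic $\h$-submodule with preimage $\tilde P\subset L_\od$, then $\h\oplus\tilde P$ is a subalgebra of $L$. It is maximal when $P$ is a maximal isotropic $\h$-submodule.

In view of Cartan's theorem we assume from now on that $L_\od\neq0$. We take $L_0=\h\oplus\tilde P$ with $P$ maximal, choose a Weisfeiler filtration, and write
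$$V=U\oplus Y,\qquad U=V_\ev,\quad Y=V_\od,\quad r=\dim U .$$
Here $Y\neq0$, since otherwise $M$ would have no odd coordinates. The image of $L_j\cap L_\ev$ in $R$ consists of vector fields vanishing to order at least $[j/d]$. Hence there is $c>0$ such that
\begin{equation}\label{growth}
\dim L/L_j\geq c\,j^m\quad\mbox{for all }j.
\end{equation}

\begin{lemma}\label{U}
Let $U\neq0$. Outside the contact case, $U=T$. In the contact case, $U=D$ and $(\g_{-2})_\ev=T/D$. In both cases $\g_{-j}$ is purely odd for $j\geq3$.
\end{lemma}
\pf
The space $U$ is a non-zero $\h$-submodule of $T$, and if $U=D$ then $[U,U]\neq0$ in $\g_{-2}$. So we only have to exclude $U=T$ in the contact case.

In that situation $\mathfrak{a}=D\oplus\bigoplus_{j\geq0}(\g_j)_\ev$ is a subalgebra of codimension one in $G_\ev$. Let $H$ be the normalizer of $\mathfrak{a}\oplus G_\od$ in $G$. It is a graded subalgebra of finite codimension, and $\dim(G/H)_\ev\leq1$. Hence $\dim G/H_j=O(j)$.

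If $Y\subset H$, then $[\g_\od,Y]\subset D$, and $D\oplus Y$ is a proper submodule of $V$. So $Y\not\subset H$. The ideal $\bigcap_jH_j$ therefore meets $V$ in a proper submodule, and $H_k\cap V=0$ for some $k$. By (G), $H_{k+j}$ has no non-zero elements of degree $0,\dots,j-1$. Thus $\dim L/L_j=O(j)$, which contradicts (\ref{growth}).
\qed

We extend linear forms on $U$ to $V$ by zero on $Y$.

\begin{lemma}\label{rankone}
Let $U\neq0$ and $\lambda\in U^*$. There is a non-zero $v\in U\cup Y$ such that, for every $j\geq0$, the space $\g_j$ contains an element which commutes with $\g_{-2},\g_{-3},\dots$ and acts on $V$ as $v\otimes\lambda^{j+1}\in{\rm Hom}(S^{j+1}V,V)$.
\end{lemma}
\pf
Let $\mathfrak{n}=\oplus_{j\geq2}\,\g_{-j}$. By Lemma \ref{U}, $\dim\mathfrak{n}_\ev=m-r$. Let $Z_j$, $j\geq0$, be the centralizer of $\mathfrak{n}$ in $\g_j$, and put $Z_{-1}=V$. Then $[V,Z_j]\subset Z_{j-1}$, and $Z_j$ embeds in ${\rm Hom}(S^{j+1}V,V)$. So $N=\oplus_jZ_j^*$ is a quotient of the $S(V)$-module $S(V)\otimes V^*$.

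In non-negative degrees, $N$ is the space of $\mathfrak{n}$-coinvariants of the graded dual of $G$. By the graded Nakayama lemma and the PBW theorem,
$$\dim L/L_j\leq c'j^{m-r}\sum_{i<j}\dim Z_i .$$
Now (\ref{growth}) shows that $N$ has dimension $r$ as an $S(U)$-module. Its support is therefore the whole of $U^*$. Since $Y$ acts nilpotently, $N$ has a one-dimensional quotient on which $V$ acts by $\lambda$. The corresponding element of $\prod_jZ_j$ has components $v\otimes\lambda^{j+1}$.
\qed

\section{The $\boldsymbol{\g_0}$-Module $\boldsymbol{\g_{-1}}$}\label{module}

An element $u\in\g_\od$ has two blocks, $a_u:U\to Y$ and $b_u:Y\to U$. Since $V$ is irreducible,
\begin{equation}\label{irr}
\mbox{the images of the $a_u$ span $Y$, and the $b_u$ have no common kernel.}
\end{equation}

\begin{proposition}\label{seven}
Let $U\neq0$. Then $\g_{-3}=0$, and one of the following holds:
\begin{itemize}
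\item[$(W)$] $\g\supset sl(V)$ and $\g_{-2}=0$;
\item[$(H)$] $r\geq2$, $spo(V)\subset\g\subset cspo(V)$, and $\g_{-2}$ is zero or an even line;
\item[$(P)$] $P(r)\subset\g\subset c\tilde P(r)$, $V$ is the standard module, and either $r\geq3$ and $\g_{-2}=0$, or $r\geq2$ and $\g_{-2}$ is an odd line;
\item[$(E)$] $r=4$, $\g=\hat P(4)$, $V$ is the standard module, and $\g_{-2}=0$;
\item[$(a)$] $r\geq2$, $Y\cong U$ as $\s$-modules, all $b_u$ are scalar, $\s$ acts trivially on $\g_{-2}$, and if $r=2$ then $\g_{-2}$ is not an odd line;
\item[$(b)$] $r=m=2$, $\g_{-2}=0$, $Y$ is a trivial two-dimensional $\s$-module, the $b_u$ fill ${\rm Hom}(Y,U)$, and $\g_\ev$ preserves a line in $Y$;
\item[$(c)$] $\s=sl_3$, $\g_{-2}=0$, and $Y=Y'\oplus Y''$ with $Y'\cong U^*$, $Y''\cong\K$. Moreover $Y'$ is $\g_\ev$-stable, and $a_u(U)\subset Y'$ if and only if $b_u(Y')=0$.
\end{itemize}
\end{proposition}
\pf
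{\em Step 1: $r=1$.} Here $\g_\od$ is a subspace $C$ of $Y\oplus Y^*$ which projects onto both summands. An even element equal to a scalar $\delta$ on $U$ and to $A$ on $Y$ acts on $C$ by
\begin{equation}\label{act}
(w,\phi)\mapsto\big((A-\delta)w,\ -\phi\circ(A-\delta)\big).
\end{equation}
Suppose that $(w,0)\in C$ and that $A=w\otimes\phi'$. Apply (\ref{act}) to $(w'',\phi'')\in C$, add $\delta(w'',\phi'')$, and subtract a multiple of $(w,0)$. We find
\begin{equation}\label{key}
2\delta\phi''-\phi''(w)\phi'\in C\cap Y^*\quad\mbox{for all }\phi''\in Y^* .
\end{equation}

By Lemma \ref{rankone}, either $\g$ contains the projector onto $U$, or $C$ contains some $(w,0)\neq0$. In the first case $C=Y\oplus Y^*$. In the second case the bracket of $(w,0)$ and $(w',\phi')$ has $\delta=\phi'(w)$ and $A=w\otimes\phi'$. Taking $\phi''=\phi'$ in (\ref{key}), we see that $C$ contains every $\phi'$ with $\phi'(w)=1$. So again $C=Y\oplus Y^*$.

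Thus $\g\supset sl(V)$. The space $\g_{-2}=[U,Y]$ is purely odd, so it is killed by $\g_\od$, and hence by $sl(V)$. If $\dim Y\geq2$, the action of $sl(Y)$ gives $\g_{-2}=0$. If $\dim Y=1$, the same follows because $sl(V)$ contains the identity. This is case $(W)$.

\smallskip
{\em Step 2.} From now on $r\geq2$, and $U$ is the standard $\s$-module. Take $v\otimes\lambda\in\g$ as in Lemma \ref{rankone}, with $\lambda\neq0$. If $v$ is even, put $y=v\otimes\lambda$. If $v$ is odd, choose $u$ with $b_u(v)\neq0$ and put $y=[u,v\otimes\lambda]$. Then $y\in\g_\ev$ kills $\g_{-2}$, has rank one on $U$, and has rank at most one on $Y$. An ideal of $\g_\ev$ which does not act on $U$ by scalars contains $\s$. Hence $\s$ acts trivially on $\g_{-2}$.

On the semisimplification of the $\g_\ev$-module $V$, the algebra $\g_\ev$ acts through a reductive quotient $\s\oplus\mathfrak{r}$, where $\mathfrak{r}$ is scalar on $U$. The $\s$-component of $y$ is non-zero. After a conjugation we may assume that it involves the highest root vector $e_\theta$. Then $e_\theta$ is a limit of multiples of conjugates of $y$ under the cocharacter $\theta^\vee$. So $e_\theta$ has rank at most one on $Y$. Consequently, as an $\s$-module,
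$$Y=Y'\oplus Y'',\qquad Y'\cong 0,\ U\mbox{ or }U^*,\qquad Y''\mbox{ trivial}.$$
If $Y'\neq0$, then it gives a composition factor of $Y$ on which $\mathfrak{r}$ acts by scalars. Hence, in this case:
\begin{itemize}
\item[$(*)$] for each $y\in\g_\ev$, the blocks $U\to U$ and $Y'\to Y'$ of $y$ differ by scalars from the actions of one and the same element of $\s$.
\end{itemize}

{\em Step 3: $Y'=0$.} Since $\s$ is trivial on $\g_{-2}$, we have $[U,Y]=0$. So $\g_{-2}$ is even: it is a line in the contact case and zero otherwise. Its annihilator in $V$ is a submodule containing $U$, whence $\g_{-3}=0$. If $\s=sl_r$ with $r\geq3$, then $U\not\cong U^*$, and (\ref{irr}) gives $(W)$.

Let $\s=sp_r$, with invariant form $\omega$. Then $\g_\od=U\otimes C$, where $C\subset Y\oplus Y^*$ projects onto both summands. The element $x\otimes(w,\phi)$ has blocks $a=w\otimes\omega(x,\cdot)$ and $b=x\otimes\phi$. Its bracket with $x'\otimes(w',\phi')$ is
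\begin{equation}\label{br}
\begin{array}{ll}
\phi(w')\,x\otimes\omega(x',\cdot)+\phi'(w)\,x'\otimes\omega(x,\cdot)&\mbox{on }U,\\[2pt]
\omega(x,x')\,(w\otimes\phi'-w'\otimes\phi)&\mbox{on }Y.
\end{array}
\end{equation}
If $C$ is the graph of a non-degenerate symmetric form, then $\g$ contains and normalizes $spo(V)$, and we are in case $(H)$. This happens in the contact case, because $\g$ preserves the bracket $V\times V\to\g_{-2}$ up to scalars. It also happens if $r\geq4$: the first operator in (\ref{br}) lies in $csp_r$, and this forces $\phi(w')=\phi'(w)$.

There remains the case $r=m=2$, $\g_{-2}=0$. Subtracting from (\ref{br}) an element of $\s$, we see that $\g$ contains the element with
$$\delta=\tfrac12\big(\phi'(w)-\phi(w')\big),\qquad A=w\otimes\phi'-w'\otimes\phi .$$
It acts on $C$ by (\ref{act}). If $C=Y\oplus Y^*$, we are in case $(W)$. Assume that $C$ is proper and is not the graph of a symmetric form. We claim that $\dim Y=2$.

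If $C$ is the graph of a non-degenerate bilinear form, then $A-\delta$ preserves this form. So $0={\rm tr}(A-\delta)=(2-\dim Y)\delta$, and $\delta$ is not identically zero. If $C$ is not a graph, then $C\cap Y$ and $C\cap Y^*$ have the same positive dimension. By (\ref{key}), $C\cap Y^*=w^\perp$ for every non-zero $w\in C\cap Y$. Hence $1=\dim(C\cap Y)=\dim Y-1$, as claimed.

To obtain $(b)$, suppose that $\g_\ev$ preserves no line in $Y$. Then $\g_\ev\supset sl(Y)$, and $C$ is the graph of a non-zero skew form $B$. It follows from (\ref{br}) that $[\g_\od,\g_\od]=\K\,1_V$, and then $\g_\ev=\s\oplus sl(Y)\oplus\K\,1_V$. The projection $\pi:\g\to sl(Y)$ is a homomorphism.

Every $u\in\g_\od$ satisfies $\omega(b_u(w'),x)=B(a_u(x),w')$. Take $u=[\gamma,w]$ with $\gamma\in\g_1$ even and $w\in Y$. Then $b_u(w')$ is skew in $w,w'$, and $a_u(x)=[[\gamma,x],w]$. Hence $[\gamma,x]$ is scalar on $Y$. So the submodule $\{v\in V\mid\pi[\g_1,v]=0\}$ contains $U$, and is equal to $V$. By Lemma \ref{easy}$(a)$, $V\oplus[\g_1,V]\oplus\prod_{j\geq1}\g_j$ is then a proper ideal of $L$, a contradiction.

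\smallskip
{\em Step 4: $Y'\neq0$.} Denote the blocks of $u\in\g_\od$ by
$$a':U\to Y',\qquad a'':U\to Y'',\qquad b':Y'\to U,\qquad b'':Y''\to U .$$
As $\s$-modules, the spaces of all $a''$ and of all $b''$ are multiples of $U^*$ and of $U$, respectively. The space ${\rm Hom}(U,Y')$ does not contain $U^*$.

Suppose that $\g$ contains an element $w\otimes\lambda\neq 0$ with $w\in Y''$. Its bracket with a suitable $u$ has rank one on $U$ and zero block $Y'\to Y'$, contrary to $(*)$. Hence
\begin{equation}\label{pure}
\g\cap{\rm Hom}(U,Y)\subset{\rm Hom}(U,Y').
\end{equation}
By $(*)$ the vector $v$ of Lemma \ref{rankone} is odd. So $\g\cap{\rm Hom}(U,Y')$ contains a decomposable tensor, and hence contains the highest component $A_1$ of $Y'\otimes U^*$. This component is $\s$ if $Y'\cong U$, and is $S^2U^*$ if $Y'\cong U^*$.

For $a\in A_1$, the element $[u,a]$ has blocks $b'a$ on $U$ and $ab'$ on $Y'$. If $Y'\cong U$, then $(*)$ says that $b'$ commutes with $\s$, so $b'$ is scalar. Otherwise $\s=sl_r$ with $r\geq3$ and $Y'\cong U^*$. Then $(*)$ says that $a(b'+b'^{\,t})$ is scalar for all symmetric $a$, so $b'$ is skew. By (\ref{irr}), the blocks $b'$ form an irreducible module $B'$, equal to $\K$ in the first case and to $\Lambda^2U$ in the second. Note that $B'\not\cong U$.

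\smallskip
{\em Step 5: $Y'\neq0$ and $Y''\neq0$.} An element $u$ of the $U$-isotypic component of $\g_\od$ has $b'=0$, so $[u,a]=ab''$ for $a\in A_1$. By (\ref{irr}) we get ${\rm Hom}(Y'',Y')\subset\g$.

Suppose that some $u$ has $a''=0$ and $b'\neq0$. Bracketing it with ${\rm Hom}(Y'',Y')$, we get ${\rm Hom}(Y'',U)\subset\g$. The bracket of a suitable rank one element of this space with an element having $a''\neq0$ then violates $(*)$. So $b'\neq0$ implies $a''\neq0$.

Applied to the $B'$-isotypic component of $\g_\od$, this gives $B'\cong U^*$. Thus $\s=sl_3$ and $Y'\cong U^*$. The $U^*$-isotypic component of $\g_\od$ has only the blocks $a''$ and $b'$, and by (\ref{pure}) it embeds in $B'$. Hence $\dim Y''=1$, and $a''=0$ if and only if $b'=0$.

The $U$-isotypic component of $\g_\ev$ lies in ${\rm Hom}(Y',Y'')$. Bracketing with $A_1$ and using (\ref{pure}), we see that it is zero. So $Y'$ is $\g_\ev$-stable. Finally, $\g_{-2}=[U,Y]$ is a trivial $\s$-module, so $[U,Y'']=0$. Applying ${\rm Hom}(Y'',Y')$ we get $[U,Y']=0$. This is case $(c)$.

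\smallskip
{\em Step 6: $Y=Y'$.} The purely odd space $\g_{-3}$ is killed by $[\g_\od,\g_\od]$, hence by $\s$. It is a quotient of $V\otimes\g_{-2}$, which has no $\s$-invariants. So $\g_{-3}=0$.

Let $Y\cong U$. If $r=2$ and $\g_{-2}$ is an odd line, then $\g$ preserves the odd form $V\times V\to\g_{-2}$ up to scalars. So $\g\subset c\tilde P(2)$, and $\g\supset P(2)$ by Step 4. Otherwise we are in case $(a)$.

Let $Y\cong U^*\not\cong U$. By $(*)$, $\g_\ev$ is the sum of $\s$ and of operators which are scalar on $U$ and on $Y$. If $\g$ contained the skew elements $a\in{\rm Hom}(U,Y)$, then $(*)$ would make $ab$ scalar for all skew $a$ and $b$, which is false. Hence $\g_\od$ is the sum of $S^2U^*$ and the graph of an $\s$-homomorphism $\Lambda^2U\to\Lambda^2U^*$.

If this homomorphism is zero, we are in case $(P)$, because $\g_{-2}$ is a quotient of the line $(U\otimes Y)^\s$. If it is non-zero, then $r=4$, $[\g_\od,\g_\od]$ contains $1_V$, and $\g=\hat P(4)$. The purely odd space $\g_{-2}$ is killed by $1_V$, so it vanishes. This is case $(E)$.
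\qed

\section{Change of the Maximal Subalgebra}\label{change}

\begin{proposition}\label{four}
The subalgebra $L_0$ can be chosen so that either $U=0$, or one of the cases $(W)$, $(H)$, $(P)$, $(E)$ holds.
\end{proposition}
\pf
In each of the cases $(a)$, $(b)$, $(c)$ we construct another isotropic $\h$-submodule $P'$ of $Q$, and enlarge it to a maximal one. We use throughout that $Q/P$ is the odd part of $\g_{-1}\oplus\g_{-2}$, and that $\mu$ embeds $P$ in ${\rm Hom}(Q/P,T)$. The restriction of this embedding to $Y$ is given by the blocks $b_u$.

{\em Case $(a)$.} We have $Q=Q^\s\oplus Q'$, where $Q'\cong U\otimes F$ is isotypic and lies in the image of $L_{-1}$. Since $S^2U$ has no invariants, $[Y,Y]=0$ in $\g_{-2}$. So $\mu(Q',Q')\subset U$. As $U\otimes U$ does not contain $U$, the space $Q'$ is isotropic.

Fix $h\in\h$, and for $q\in Q'$ let $e(q)$ be the $Q^\s$-component of $hq$. The invariance of $\mu$ gives
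$$\mu(e(q),q')+\mu(q,e(q'))=0 .$$
For $q=x\otimes f$ and $q'=x'\otimes f'$, the two terms are multiples of $x'$ and of $x$. So both vanish when $x,x'$ are independent, and therefore $\mu(e(q),Q')=0$.

The invariant $e(q)$ lies in the image of $L_{-1}$, hence in $P$. It is represented by some $u\in\g_\od$ with $b_u=0$. Since $[Y,Y]=0$, such a $u$ kills $(\g_{-2})_\od=[U,Y]$. Thus $\mu(e(q),Q^\s)\subset U^\s=0$, and $e(q)=0$. So $P'=Q'$ is an $\h$-submodule.

The $\s$-module $Q/P'$ is trivial, so the new subalgebra is not of type $(a)$ or $(c)$. If $r=m=2$, then the old $\g_{-2}$ is zero and $\dim Q^\s=1$. So it is not of type $(b)$ either.

{\em Case $(b)$.} Here $Q=Q^\s\oplus P$, with $Q^\s\cong Y$ isotropic and $P={\rm Hom}(Y,U)$. Let $\ell\subset Y$ be a $\g_\ev$-stable line, let $P_\ell=\{b\in P\mid b(\ell)=0\}$, and put $P'=\ell\oplus P_\ell$. This is an isotropic subspace, and $P_\ell$ is $\h$-stable. For $w\in\ell$ and $h\in\h$ we have $hw\in\ell+b$ with $b\in P$. The equality $\mu(hw,w)=0$ gives $b\in P_\ell$. So $P'$ is an $\h$-submodule. Since $Q/P'\cong\K\oplus U$, the new subalgebra is not of type $(b)$ or $(c)$.

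{\em Case $(c)$.} Let $Q_1\subset Q$ be the preimage of $Y'$, and let $P_1=\{b\in P\mid b(Y')=0\}$. Both are $\h$-submodules. We have $P_1\cong U$, $P/P_1\cong U^*$ and $Q_1/P_1\cong U^*\oplus U^*$.

By the last assertion in $(c)$, the bracket of $L$ induces an $\h$-invariant pairing
$$Q_1/P_1\times T\to Q/Q_1\cong\K ,$$
which is non-zero on $P/P_1$. Let $P'/P_1$ be its left kernel. Then $P'\cong U\oplus U^*$ is an $\h$-submodule. It is isotropic, because $S^2(U\oplus U^*)$ does not contain $U$.

By construction, the subalgebra $\h\oplus\tilde P'$ preserves the proper subspace $L_\ev\oplus\tilde Q_1$ of $L$, which strictly contains it. So a maximal subalgebra containing $\h\oplus\tilde P'$ either has odd codimension less than $4$, or acts reducibly on its quotient of $L$. In both cases it is not of type $(c)$.

Thus after at most two changes none of $(a)$, $(b)$, $(c)$ holds.
\qed

\section{Reconstruction of $\boldsymbol{L}$}\label{reconstruction}

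Put $k=\dim Y\geq1$. We shall often use that $L$, being simple, has no non-zero characters.

\begin{proposition}\label{W}
In case $(W)$, $L$ is isomorphic to $W(m,k)$ or $S(m,k)$.
\end{proposition}
\pf
Regard $G$ as an algebra of polynomial vector fields on $V$. Fix linear coordinates, among them an even one $x$ and an odd one $\theta$. By Lemma \ref{rankone}, the vectors $v$ such that $x^j\d_v\in G$ for all $j$ form a non-zero subspace. It is stable under the stabilizer of $x$ in $sl(V)$, so it contains $Y$.

Bracket $x^j\d_\theta$ repeatedly with the elements $z\d_x$, where $z\neq x,\theta$ is a coordinate. We get $f\d_\theta\in G$ for all $f$ independent of $\theta$. One more bracket, with $\theta\d_x$, gives $\theta\d_x(f)\d_\theta\pm f\d_x\in G$. Thus $G$ contains the divergences of all bivector fields $f\,\d_x\wedge\d_\theta$.

The constant bivectors with this property form an $sl(V)$-submodule, and $\d_x\wedge\d_\theta$ generates $\Lambda^2V$. Hence $G$ contains the divergences of all polynomial bivector fields. These span a dense subspace of $S(m,k)$, which has codimension at most one among the divergence-free fields.

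If $\g=sl(V)$, then $L$ preserves a volume form and is open in its stabilizer. So $L=S(m,k)$ by Lemma \ref{easy}$(b)$. The case $(m,k)=(1,1)$ does not occur, since $S(1,1)$ has an infinite-dimensional abelian ideal.

If $\g=gl(V)$, then $L$ is the completion of $G$. The divergence cannot be constant on $G$, since it would be a non-zero character. The space ${\rm div}\,G$ is stable under the divergence-free elements of $G$. So it contains $\theta$, and then it contains all polynomials. Hence $L$ is open in $W(m,k)$, and $L=W(m,k)$.
\qed

\begin{proposition}\label{H}
In case $(H)$, $L$ is isomorphic to $H(m,k)$ or $K(m,k)$.
\end{proposition}
\pf
Let $\g_{-2}=0$. If $\g=cspo(V)$, then $L$ is the completion of $G$, and each element of $G$ multiplies the constant symplectic form $\omega$ by a function $f$. Then $df\wedge\omega=0$. Since $k\geq1$, the function $f$ is constant, and we get a non-zero character.

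So $\g=spo(V)$, and $L$ preserves a non-degenerate even 2-form $\omega$ on $M$. The value of $d\omega$ at the origin is an even $\s$-invariant 3-form on $V$. It is zero, because $-1\in Sp(U)$ acts on even 3-forms by $-1$. Hence $d\omega=0$ and $L\subset H(m,k)$.

If $\g_{-2}\neq0$, then $R=K_m$ and $\g=cspo(V)$. So $L$ is the completion of $G$, and $L\subset K(m,k)$.

In both cases we use generating functions. Let $z_i$ be the even and $\theta_a$ the odd generating functions of degree one. By Lemma \ref{rankone}, $G$ contains all powers of linear forms in the $z_i$, hence all polynomials in the $z_i$. Bracketing with the elements $z_i\theta_a\in\g$, and using induction on the degree in $\theta$, we get all polynomials in $z$ and $\theta$. In the Hamiltonian case this proves $L=H(m,k)$.

In the contact case let $t$ be the remaining variable. We have $[\g_{-2},\g_1]\neq0$, since otherwise $\g_{-2}$ would be an ideal. So $[\g_{-2},\g_1]=V$, and $tz_i\in G$. For $f=f(z,\theta)$ homogeneous, $[tz_i,t^lf]$ is equal to $t^{l+1}\{z_i,f\}$ plus a multiple of $t^lz_if$. Induction on $l$ gives $L=K(m,k)$.
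\qed

\begin{proposition}\label{E}
In case $(E)$, $L$ is isomorphic to $E(4,4)$.
\end{proposition}
\pf
Since $1_V\in\g$, we have $R=W_4$, and $L$ is the completion of $G$. So $L$ lies in the full prolongation of $\hat P(4)$, which is $E(4,4)$ \cite{S}, \cite{CK}. The even part of $E(4,4)$ is $W_4$, hence it lies in $L$. The odd part is the $W_4$-module $\Omega^1(4)^{-1/2}$, which is topologically irreducible \cite{R}.
\qed

We turn to case $(P)$ and write $n=r$. Then $\s=sl_n$, $Y\cong U^*$ and $\g_\od\cong S^2U^*\oplus\Lambda^2U$. We identify $G$ with a graded subalgebra of $HO(n,n)$ or $KO(n,n+1)$, with $U$ spanned by the $\xi_i$ and $Y$ by the $x_i$. Let $G'$ be the space of polynomials in $x,\xi$ which represent elements of $G$, and let $\g'_1$ be the space of cubic ones. By ${\rm Im}\,\Delta$ and ${\rm Ker}\,\Delta$ we mean the image and the kernel of $\Delta$ on polynomials in $x,\xi$. The Poincar\'e lemma gives ${\rm Ker}\,\Delta={\rm Im}\,\Delta\oplus\K\Pi$.

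\begin{lemma}\label{delta}
We have $G'\supset{\rm Im}\,\Delta$. If $\Delta\g'_1\neq0$, then $G'$ has finite codimension in the space of all polynomials in $x,\xi$.
\end{lemma}
\pf
By Lemma \ref{rankone}, $G'$ contains all polynomials in $x$. Suppose that it contains all $\Delta(f(x)\xi_I)$ for a non-empty set $I$, and take $i\in I$, $j\notin I$. For $F=\Delta(f\xi_I)$ we have
$$[\xi_i\xi_j,F]=\pm\Delta(\xi_i\xi_jF)=\pm\Delta\big(\d_{x_i}(f)\,\xi_{I\cup\{j\}}\big).$$
Induction on $|I|$ proves the first claim.

If $\Delta\g'_1\neq0$, then $\Delta\g_1'=V$. The space $\Delta G'$ is stable under brackets with ${\rm Im}\,\Delta$. So it contains $[\xi_1,{\rm Im}\,\Delta]=\d_{x_1}{\rm Im}\,\Delta={\rm Im}\,\Delta$, and the second claim follows.
\qed

We shall use that the $sl_n$-invariant functions in $\mathcal{O}$ are spanned by
\begin{equation}\label{inv}
1,\quad\Phi,\quad\Pi,\quad\tau,\quad\tau\Phi,\quad\tau\Pi .
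\end{equation}
Once $L$ is embedded in $HO(n,n)$ or $KO(n,n+1)$, we may assume, by the Levi--Malcev theorem, that $\s$ is the standard subalgebra $sl_n$.

\begin{proposition}\label{HO}
In case $(P)$ with $\g_{-2}=0$, $L$ is isomorphic to $HO(n,n)$, $SHO(n,n)$ or $SHO^\sim(n,n)$.
\end{proposition}
\pf
Here $n\geq3$, and $L$ preserves a line bundle of 2-forms on $M$. Choose an $\s$-invariant generator $\omega$; it is a non-degenerate odd form. There are no non-zero $\s$-invariants among the odd 3-forms $\Lambda^2U^*\otimes U\oplus S^3U$ on $V$, nor among the even 2-forms $\Lambda^2U^*\oplus S^2U$.

The class of $d\omega$ modulo $\Omega^1\wedge\omega$, divided by $\omega$, is $L$-invariant and vanishes at the origin. Hence $d\omega=\alpha\wedge\omega$ for a unique 1-form $\alpha$. The even 2-form $d\alpha$ does not depend on the generator, so it is $L$-invariant and vanishes. After rescaling we may therefore assume that $d\omega=0$. Then $L$ multiplies $\omega$ by constants, hence preserves it. Thus $L\subset HO(n,n)$.

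If $\Delta\g_1\neq0$, then $L=HO(n,n)$ by Lemmas \ref{delta} and \ref{easy}$(b)$. Let $\Delta\g_1=0$. The supertrace on $V$ is a character of $L_0$, and it extends uniquely to an $\s$-invariant linear form $\chi$ on $L$. This form vanishes on $[L_0,L_0]$, and on $[L_1,L]$ because $\Delta\g_1=0$. It vanishes on the remaining brackets, because there are no even $\s$-invariant pairings on $V\times V$ or $V\times\g$. So $\chi$ is a character of $L$, and $\chi=0$.

Hence $L$ preserves a volume form. By (\ref{inv}), this form is a constant multiple of $(1+b\,\Pi)v$, where $v$ is the standard volume form and $b=0$ for odd $n$. Rescaling the variables, we may take $b\in\{0,1\}$. The leading terms of the elements of the stabilizer of this form lie in ${\rm Ker}\,\Delta$. So $L$ is open in the stabilizer, by Lemma \ref{delta}. By Lemma \ref{easy}$(b)$, $L=SHO(n,n)$ if $b=0$, and $L=SHO^\sim(n,n)$ if $b=1$.
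\qed

\begin{proposition}\label{KO}
In case $(P)$ with $\g_{-2}\neq0$, $L$ is isomorphic to $KO(n,n+1)$, $SKO(n,n+1;\beta)$, $SKO^\sim(n,n+1)$ or $SKO^\approx(n,n+1)$.
\end{proposition}
\pf
The subspace $L_{-1}$ defines an $L$-invariant odd contact distribution on $M$. So $L\subset KO(n,n+1)$.

Suppose that $[\g_{-2},\g_1]=0$, and let $z\in L$ be an $\s$-invariant lift of a generator of $\g_{-2}$. Then ${\rm ad}\,z$ induces an odd $\s$-homomorphism $\g\to L/(L_0+\K z)\cong V$, and any such map is zero. Also $[z,z]\in\h$, because $T^\s=0$. So $L_0+\K z$ is a proper subalgebra, contrary to the maximality of $L_0$. Hence $\d_\tau\g_1=V$.

The space $\d_\tau G$ is stable under brackets with $G'$, so it contains $[V,G']\supset{\rm Im}\,\Delta$. If $\Delta\g'_1\neq0$, then by Lemma \ref{delta} both $G'$ and $\d_\tau G$ have finite codimension among the polynomials in $x,\xi$. In that case $L=KO(n,n+1)$.

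Let $\Delta\g'_1=0$. Then $\delta_0$ induces a $P(n)$-homomorphism $\g_1/\g'_1\to V$, and so does $\delta_1-\delta_0$. The latter is an isomorphism. By Schur's lemma, $\delta_\beta(\g_1)=0$ for some $\beta\in\K$. By induction, $\delta_\beta(\g_j)$ is killed by $V$ for $j\geq2$, and hence is zero.

The space $[V,\g_1]$ is killed by $\delta_\beta$ and does not commute with $\g_{-2}$. So $\g$ contains $h_0=\tau+\beta\Phi$. If $\g=c\tilde P(n)$, then $L$ is the completion of $G$, and $\delta_\beta$ is a non-zero character of $L$. Therefore $\g=P(n)+\K h_0$.

It follows that $L$ preserves a section $e^\varphi v_\beta$, where $\varphi$ is even and vanishes at the origin. The leading terms of elements of $S_\beta(\varphi)$ lie in $S_\beta(0)$. If $f_0+\tau f_1\in S_\beta(0)$, with $f_0,f_1$ independent of $\tau$, then $\Delta f_1=0$; and if moreover $f_1=0$, then $\Delta f_0=0$. Since $G'$ and $\d_\tau G$ contain ${\rm Im}\,\Delta$, we conclude that $L$ is open in $S_\beta(\varphi)$.

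It remains to find $\varphi$. Let $\Psi$ be the even one, and $\Psi'$ the odd one, of the functions $\Pi$ and $\tau\Pi$. By (\ref{inv}),
$$\varphi=a\,\tau\Phi+b\,\Psi ,$$
and an $\s$-invariant lift of $h_0$ to $L$ has the form $h_0+c\,\Psi'$. Hence
\begin{equation}\label{eq}
X_{h_0}(\varphi)+c\,\delta_\beta(\Psi')+c\,X_{\Psi'}(\varphi)=0 .
\end{equation}
The field $X_{h_0}$ acts on $x_i$, $\xi_i$, $\tau$ with eigenvalues $1+\beta$, $1-\beta$, $2$. The field $X_{\Psi'}$ raises the degree in $\xi$ by at least $n-1$. So the part of (\ref{eq}) which is linear in $\xi$ reads $4a\,\tau\Phi=0$. Thus $a=0$, and $X_{\Psi'}(\varphi)=0$.

If $n$ is odd, then $\delta_\beta(\Pi)=0$, and (\ref{eq}) becomes $b\,(n+2-n\beta)=0$. If $n$ is even, then $\delta_\beta(\tau\Pi)=2n(1-\beta)\Pi$. So for $\beta\neq1$ we can make $b=0$ by an automorphism $\exp(t\,{\rm ad}\,\tau\Pi)$.

Rescaling the $\xi_i$ and $\tau$, we may assume that $b\in\{0,1\}$. We are left with three possibilities:
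$$\varphi=0;\qquad \varphi=\tau\Pi,\ \ \beta=\tfrac{n+2}{n},\ \ n\mbox{ odd};\qquad \varphi=\Pi,\ \ \beta=1,\ \ n\mbox{ even}.$$
Lemma \ref{easy}$(b)$ and Proposition \ref{new} now give the result.
\qed

\section{Consistent Gradings}\label{consistent}

If $U=0$, then $\g_j$ has the parity of $j$, that is, the grading of $G$ is consistent. We use the classification of such gradings in the following form (\cite[\S5]{K}, with \cite{CK} and \cite{CCK}; see \cite[\S1]{Aut} for the gradings).

\begin{theorem}[Kac]\label{kac}
Let $G$ be an infinite-dimensional consistently graded Lie superalgebra of finite depth satisfying {\rm (G)}, with no non-zero graded ideals in $\oplus_{j\leq-2}\,\g_j$. Then $S\subset G\subset Der\,S$, where $S$ is the polynomial part of one of
$$K(1,n),\quad E(1,6),\quad E(3,6),\quad E(3,8),\quad E(5,10)$$
in the principal grading, or of $S(1,2)$ or $SHO(3,3)$ in the grading of type $(2|1,1)$ or $(2,2,2|1,1,1)$, respectively.
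\end{theorem}

\begin{proposition}\label{cons}
If $U=0$, then $L$ is isomorphic to one of the superalgebras named in Theorem \ref{kac}.
\end{proposition}
\pf
The Lie algebra $\g$ is reductive, and its centre acts on $V$ by scalars. If the centre is non-zero, then $L$ is the completion of $G$. So $G$ is simple, and Theorem \ref{kac} applies directly.

Let $\g$ be semisimple, and let $J$ be the largest graded ideal of $G$ in $\oplus_{j\leq-2}\,\g_j$. Apply Theorem \ref{kac} to $G/J$. Since $S$ does not contain its grading operator, it is $E(5,10)$ or $SHO(3,3)$. Their algebras of outer derivations are $\K$ and $gl_2$. So either $G/J=E(5,10)$ and $\g=sl_5$, or $S=SHO(3,3)$ and $\g=sl_3\oplus sl_2$.

As $\g$ is semisimple, we are not in the contact case. Hence $\g_{-2}=T$, $\g_{-4}=0$ and $J=\g_{-3}$. The centre of $SL_5$, respectively $SL_3$, together with the parity, defines a $\Z/N\Z$-grading of $L$ in which $\g_j$ has class $j$. Here $N=10$, respectively $N=6$.

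Lift $J$ to a subspace $\tilde J$ of class $-3$. All classes other than $-1,-2,-3$ lie in $L_0$, and $[J,\g_1]=[J,\g_2]=0$. So $L_0+\tilde J$ is a proper subalgebra, and $J=0$.

Let $S=SHO(3,3)$. Define a map $L\to sl_2$ as the projection $L_0\to\g\to sl_2$ on the class $0$, and as zero on the other classes. Since $[\g_{-j},\g_j]\subset S$ for $j=1,2$, this is a non-zero homomorphism. That is impossible.

Let $G=E(5,10)$. Then $G_\ev$ is simple, so $L_\ev=R=S_5$. The projection $L_\od\to V=\Lambda^2T^*$ induces an $S_5$-homomorphism $\iota$ from $L_\od$ to the coinduced module $\Omega^2$. It sends $L_{2j-1}$ to forms vanishing to order $j$. It is injective on each $\g_{2j-1}$, because no non-zero element of positive degree of $E(5,10)$ commutes with $\g_{-2}$.

The value of $d\,\iota(a)$ at the origin depends only on $a$ modulo $L_3$. Neither $\g_{-1}$ nor $\g_1$ contains $\Lambda^3T^*$, so this value is zero. By transitivity, $d\circ\iota=0$. Comparing dimensions, we see that $\iota$ identifies $L_\od$ with the closed 2-forms. The bracket $S^2L_\od\to S_5\subset\Omega^4$ is $S_5$-invariant, so it is determined by its value $\mu$ at the origin. Hence it is a non-zero multiple of the wedge product, and $L\cong E(5,10)$.
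\qed

Cartan's theorem and Propositions \ref{four}, \ref{W}--\ref{E}, \ref{HO}, \ref{KO} and \ref{cons} together give our main result. The simplicity of the new series was shown in Proposition \ref{new}.

\begin{theorem}\label{main}
Up to isomorphism, the simple infinite-dimensional linearly compact Lie superalgebras over an algebraically closed field of characteristic zero are the following:
\begin{itemize}
\item[$(a)$] $W(m,n)$; $S(m,n)$ with $(m,n)\neq(1,0),(1,1)$; $H(m,n)$ with $m$ even; $K(m,n)$ with $m$ odd (here $m\geq1$, $n\geq0$);
\item[$(b)$] $HO(n,n)$, $n\geq2$; $SHO(n,n)$, $n\geq3$; $KO(n,n+1)$, $n\geq1$; $SKO(n,n+1;\beta)$, $n\geq2$;
\item[$(c)$] $SHO^\sim(n,n)$, $n\geq2$ even; $SKO^\sim(n,n+1)$, $n\geq3$ odd;
\item[$(d)$] $SKO^\approx(n,n+1)$, $n\geq2$ even;
\item[$(e)$] $E(1,6)$, $E(3,6)$, $E(3,8)$, $E(4,4)$, $E(5,10)$.
\end{itemize}
\end{theorem}

\begin{remark}\em
The superalgebra $SKO^\approx(n,n+1)$ has growth $n\geq2$. So the list of superalgebras of growth one is unchanged. It is this list that enters the classification of finite simple Lie conformal superalgebras \cite{FK}, and through it the recent work \cite{CLY} on the Kac--van de Leur conjecture.
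\end{remark}

\section{Automorphisms and $\boldsymbol{\F}$-Forms}\label{forms}

In this section $L=SKO^\approx(n,n+1)$, and $L_0$ is its intersection with the principal subalgebra of $KO(n,n+1)$. By Proposition \ref{new}, $V$ is irreducible and $[\g_{-2},\g_1]=V$, so $L_0$ is maximal. Its even part is $\h$, because $\s=sl_n$ acts irreducibly on $(L/L_0)_\ev$.

\begin{lemma}\label{invariant}
The subalgebra $L_0$ is invariant under $Aut\,L$.
\end{lemma}
\pf
As $\s$-modules, $Q/P\cong\K\oplus U^*$ and $P\cong\Lambda^2U\oplus U$, and $\mu(\Lambda^2U,U^*)\neq0$. An automorphism preserves $\h$ and $\mu$. So it maps $P$ to an isotropic $\h$-submodule $P'$ whose $\s$-constituents have the same dimensions as those of $P$. If $n\geq4$, then $Q$ is multiplicity free, and $P'=P$.

Let $n=2$. By Proposition \ref{new}, $S_1(\Pi)$ contains $\xi_i$ and $y_i=(1-\frac12\Pi)(\tau x_i+\frac13\Phi x_i)$. Hence $L$ contains
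$$h=\tfrac12\sum_i[\xi_i,y_i]=\tau+\Phi-\tfrac12\tau\Pi .$$
The space $Q^\s$ is spanned by the classes of $e=1-\frac12\Pi$ and of $\Pi$. We have $[h,e]=-2e+\Pi$ and $[h,\Pi]=-2\Pi$. So the only $h$-stable line in $Q^\s$ is $\K\Pi$, and $P'$ contains it. The other constituent of $P'$ is the unique copy of $U$ orthogonal to $\Pi$. Again $P'=P$.
\qed

Let $Autgr\,L$ be the group induced by $Aut\,L$ on $G$, as in \cite{Aut}.

\begin{theorem}\label{aut}
We have $Autgr\,L\cong SL_n\times\K^\times$, where $t\in\K^\times$ acts by $(x,\xi,\tau)\mapsto(tx,\xi,t\tau)$. The superalgebra $L$ is not isomorphic to any of those in parts $(a)$, $(b)$, $(c)$, $(e)$ of Theorem \ref{main}.
\end{theorem}
\pf
The group $SL_n\times\K^\times$ acts by linear contact transformations which preserve the line spanned by $\rho=(1+\Pi)v_1$. So it acts on $L$.

Conversely, by Lemma \ref{invariant}, an automorphism $\sigma$ of $L$ is induced by a contact transformation of $M$ preserving $\K\rho$. Its action on $V$ normalizes $P(n)$. Modulo $SL_n$, it therefore acts on $G$ as a scaling $(x,\xi,\tau)\mapsto(tx,t'\xi,tt'\tau)$ \cite[Proposition 1.2$(f)$]{Aut}.

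After composing with an element of $\exp({\rm ad}\,(L_1)_\ev)$, we may assume that $\sigma$ commutes with $\s$. By (\ref{inv}), $\sigma$ is then the product of the scaling and of some $\exp(c\,{\rm ad}\,\tau\Pi)$. The second factor fixes $\rho$, so the scaling fixes $\Pi$. Thus $t'^{\,n}=1$, and the scaling lies in $SL_n\times\K^\times$.

In particular, $Autgr\,L$ does not contain all the scalings with $t=t'$, so the filtration of $L$ does not come from a grading. For the superalgebras in $(a)$, $(b)$, $(c)$, $(e)$, the maximal open subalgebras invariant under inner automorphisms are listed in \cite[Theorem 3.3]{Aut}. All of them are graded, except for the subprincipal subalgebra of $H(m,1)$ and the principal subalgebras of $SHO^\sim$ and $SKO^\sim$. None of these exceptions has codimension $(n|n+1)$ with $n$ even, while $L_0$ does.
\qed

\begin{corollary}
Let $\F$ be a field with algebraic closure $\K$. Then $SKO^\approx(n,n+1)$ has exactly one $\F$-form up to isomorphism. Together with the forms listed in \cite[Theorem 5.15]{Aut}, these give all $\F$-forms of all simple infinite-dimensional linearly compact Lie superalgebras over $\K$.
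\end{corollary}
\pf
The superalgebra $L$ is defined over $\mathbb{Q}$, and its $\F$-forms are classified by $H^1(Gal,Aut\,L)$ \cite[Proposition 5.2]{Aut}. The kernel of $Aut\,L\to Autgr\,L$ is prounipotent, so it has trivial first Galois cohomology, as in \cite[Proposition 5.4]{Aut}. The same is true of $SL_n\times\K^\times$. Hence $H^1(Gal,Aut\,L)$ is trivial. The last statement follows from Theorem \ref{main}.
\qed

\end{document}
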